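# Bloch–Kato Selmer groups of almost all automorphic lifts over arbitrary number fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that almost all conjugate self-dual automorphic representations in a congruence class satisfy the Bloch–Kato vanishing conjecture in non-negative weight, for any given tensor construction of their Galois representations and over any given number field. Neither the number field nor the tensor construction needs to be accessible to automorphic methods. In the central weight, we obtain the minimalist bound for arbitrary Artin twists of modular abelian varieties.

## 1. Introduction

Let $K$ be a number field, and let $V$ be a geometric $p$-adic representation of $G_K$, pure of weight $w$. The conjectures of Bloch and Kato [BK] predict that
$$H^1_f(K,V)=0\qquad\text{if } w\ge 0 .$$
By Poitou–Tate duality, this also determines the dimension of the Selmer group whenever $w\le -2$.

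A'Campo, Hevesi, Thorne and Whitmore [AHTW1] prove this prediction when $K$ is a CM field and $V$ is the adjoint of an automorphic Galois representation which is pure and has enormous image. Patching imposes both restrictions. The Selmer group has to be the tangent space of a deformation problem of regular weight, and there must be Galois representations attached to automorphic forms over $K$. Here we remove both restrictions, for almost all members of a congruence class.

Let $F$ be a CM field. Let $\pi$ be a cuspidal, regular algebraic, conjugate self-dual automorphic representation of $\mathrm{GL}_n(\mathbb A_F)$, $n\ge2$, unramified at the places that are not split over $F^+$. Let $\iota:\overline{\mathbb Q}_p\to\mathbb C$ be an isomorphism. We assume that $(p,\iota)$ is *good* (Definition 3.2). The main requirements are that $r_{\pi,\iota}$ is minimally ramified and that its residual image contains $\mathrm{SL}_n(\mathbb F_p)$.

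For a finite set $Q$ of Taylor–Wiles places, let $\mathcal A(Q)$ be the set of conjugate self-dual $\pi'$ which are congruent to $\pi$, have the same weight and central character, and are minimally ramified outside $Q$. Given a set $\mathcal P$ of such places, we say that a property holds for *almost all $\pi'$ with level in $\mathcal P$* if the following is true. Take the proportion of $\pi'\in\mathcal A(Q)$ for which it fails, and average it over the $Q\subset\mathcal P$ with $\prod_{v\in Q}q_v\le X$. Then this average tends to $0$ as $X\to\infty$.

**Theorem.** *Let $K/F$ be any finite extension, let $\xi$ be any irreducible algebraic representation of $\mathrm{GL}_n$ of dimension greater than $1$, and let $j$ be an integer such that $\xi(r_{\pi,\iota})(j)$ has non-negative weight. Suppose that $(p,\iota)$ is good, and that $p$ is sufficiently large in terms of $\pi,K,\xi,j$. Then*
$$H^1_f\big(K,\xi(r_{\pi',\iota})(j)\big)=0$$
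*for almost all $\pi'$ with level in $\mathcal P(\xi,K)$. In particular, $H^1_f(K,\operatorname{ad}r_{\pi',\iota})=0$ for almost all $\pi'$.*

Here $\mathcal P(\xi,K)$ is an explicit Chebotarev set of positive density, defined in 5.2. The last assertion also uses the finiteness of the class group of $K$, to deal with the scalar matrices.

The method has two further consequences. The first concerns extensions between representations with the same Hodge–Tate weights.

**Corollary.** *Suppose that $n\ge3$. Let $\pi_0$ be an everywhere unramified, cuspidal, regular algebraic representation of $\mathrm{GL}_n(\mathbb A_F)$ of the same weight as $\pi$. Suppose that $(p,\iota)$ is good, that $p$ is large, and that $\bar r_{\pi_0,\iota}$ is irreducible and independent of $\bar r_{\pi,\iota}$. Then $H^1_f(F,\operatorname{Hom}(r_{\pi_0,\iota},r_{\pi',\iota}))=0$ for almost all $\pi'$.*

(See Corollary 5.4. The representation $\pi_0$ need not be polarizable.) The second concerns the central weight, and uses the analogous families of modular forms.

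**Corollary.** *Let $A_0/\mathbb Q$ be an elliptic curve without complex multiplication, let $K/\mathbb Q$ be any finite Galois extension, and let $p$ be large. Then almost all modular abelian varieties $A$ congruent to $A_0$ have the following property. An irreducible representation of $\operatorname{Gal}(K/\mathbb Q)$ occurs in $A(K)\otimes_{\operatorname{End}A}\overline{\mathbb Q}_p$ at most once, and it can occur only if it is orthogonal.*

(See Corollary 5.5. If $[K:\mathbb Q]$ is odd, it follows that $A(K)$ and $A(\mathbb Q)$ have the same rank.)

The theorem appears below as Corollary 5.3. All three statements come from Theorem 4.2.

We next describe earlier work. Adjoint Selmer groups have been treated by the Taylor–Wiles method in [DFG, NT, AHTW1], among other papers, over totally real or CM fields. Euler systems bound the Selmer groups of modular forms twisted by certain Artin representations of dimension $1$, $2$ or $4$, given the non-vanishing of an $L$-value [Ka, KLZ, DR]. Neither method is known to apply to a general Artin twist or a general tensor construction.

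The statistical results closest to ours keep the Galois representation fixed and twist it by characters; see Mazur–Rubin [MR] and Smith [Sm], and on the analytic side Kriz–Nordentoft [KN]. Twisting does not change an adjoint representation, so we vary the representation in the direction of $\mathrm{SL}_n$ instead.

Here is the idea of the proof. As $\pi'$ varies in $\mathcal A(Q)$, the Selmer groups are controlled by the fibres of one module over a deformation ring $R_Q$. We need to show that a Fitting ideal of this module contains an element vanishing to bounded order, and this is a first-order question. The obstruction to deforming a residual Selmer class along a tangent vector is a non-abelian version of the tame height pairing of Mazur and Tate [MT]. Global reciprocity expresses it in terms of Frobenius elements in a Heisenberg extension, together with terms that are hard to control.

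We use Taylor–Wiles places in pairs, whose Frobenius elements differ by a commutator and at which the tangent vector has opposite residues. (Pairs of auxiliary places are used for a different purpose in [KLR].) Everything then cancels except the commutator, which can be chosen freely. Almost every level contains such pairs, with $q_v-1$ divisible by a large power of $p$.

We should say plainly what is not proved. We do not establish the conjecture for any prescribed representation, and in particular not for $\pi$ itself. That remains the main problem left open by [AHTW1]. Unlike that paper, we also need polarizability and hypotheses on the residual representation.

### Notation

For a finite place $v$ of a number field, $q_v$ is the size of the residue field $k(v)$, and $I_v$ is the inertia group. We write $E\subset\overline{\mathbb Q}_p$ for a finite extension of $\mathbb Q_p$, which we enlarge freely. It has ring of integers $\mathcal O$, uniformizer $\varpi$ and residue field $\mathbb F$. A bar denotes reduction modulo $\varpi$, and $\mathbb F[\varepsilon]$ is the ring of dual numbers. The cyclotomic character has Hodge–Tate weight $-1$.

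## 2. Preliminaries in commutative algebra

**2.1. Lemma.** *Let $R$ be a finite $\mathcal O$-algebra, let $\mathcal X$ be a finite $R$-module, and let $b\ge 0$. The number of $\mathcal O$-algebra homomorphisms $x:R\to\overline{\mathbb Q}_p$ with $\dim \mathcal X\otimes_{R,x}\overline{\mathbb Q}_p>b$ is at most $\dim_{\mathbb F}R/(\varpi,\operatorname{Fitt}_b\mathcal X)$.*

*Proof.* These homomorphisms factor through $R/\operatorname{Fitt}_b\mathcal X$, so their number is at most the $\mathcal O$-rank of this ring. ∎

**2.2. Lemma.** *Let $P$ be a finite $p$-group, and let $M$ be a finite $\mathbb F[P]$-module. Then $\dim M\le |P|\dim M_P$.*

*Proof.* By Nakayama's lemma, $M$ is generated by $\dim M_P$ elements. ∎

**2.3. Lemma.** *Let $A$ be a quotient of $\mathbb F[[x_1,\dots,x_m]]$, $m\ge1$, with $\mathfrak m_A^D=0$. Let $\mathcal X$ be a finite $A$-module, and put $s=\dim \mathcal X/\mathfrak m_A\mathcal X$. Suppose that, for some $\mathbb F$-algebra homomorphism $A\to\mathbb F[\varepsilon]$, the image of*
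$$\operatorname{Hom}_A(\mathcal X,\mathbb F[\varepsilon])\to\operatorname{Hom}_A(\mathcal X,\mathbb F)$$
*has dimension at most $b$. Then $\dim_{\mathbb F}A/\operatorname{Fitt}_b\mathcal X\le sD^{m-1}$.*

*Proof.* If $b\ge s$, the Fitting ideal is the unit ideal, so assume $b<s$. Present $\mathcal X$ on $s$ generators. The matrix of relations has entries in $\mathfrak m_A$, so its image over $\mathbb F[\varepsilon]$ has the form $\varepsilon B$. The hypothesis says that $\operatorname{rank}B\ge s-b$.

Lift the entries to $\mathbb F[[x_1,\dots,x_m]]$. Some minor $f$ of size $s-b$ then has order exactly $s-b$, because its homogeneous part of that degree is non-zero on the given tangent vector. The dimension of $\mathbb F[[x]]/(f,\mathfrak m^D)$ is the number of monomials with degree in $[D-(s-b),D)$. This is at most $sD^{m-1}$. ∎

## 3. Deformation rings

**3.1.** We treat two cases together.

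- **(U)** $F$ and $\pi$ are as in the introduction.
- **(M)** $F=F^+=\mathbb Q$, $n=2$, and $\pi$ is the regular algebraic representation attached to a cuspidal newform of weight at least $2$.

Choose a model $r:G_F\to\mathrm{GL}_n(\mathcal O)$ of $r_{\pi,\iota}$, with $\mathbb F$ containing the eigenvalues of all elements of $\bar r(G_F)$.

**3.2. Definition.** The pair $(p,\iota)$ is *good* if the following hold.

1. We have $p>2n+2$, and $F$ and $\pi$ are unramified above $p$. The Hodge–Tate weights of $r$ lie in an interval of length $p-2$. In case (U), the $p$-adic places of $F^+$ split in $F$.
2. At each finite place $v\nmid p$, $r$ is a minimally ramified lift of $\bar r$, in the sense of [CHT, §2.4.4].
3. For a suitable model, $\bar r(G_F)$ contains $\mathrm{SL}_n(\mathbb F_p)$.

Condition (2) is empty if $\pi$ is everywhere unramified. From now on, $(p,\iota)$ is good.

**3.3.** In case (M), put $\rho=r$. In case (U), let $\rho:G_{F^+}\to\mathcal G_n(\mathcal O)$ be an extension of $r$ to the group $\mathcal G_n$ of [CHT, §2.1]. In both cases, $G_{F^+}$ acts on $\mathrm{SL}_n$ by conjugation through $\rho$, and therefore on $\mathfrak g=\mathfrak{sl}_n(\mathbb F)$. This is a simple Lie algebra and an absolutely irreducible Galois module.

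The representation $\rho$ is odd; in case (U), this is the main theorem of [BC]. Thus, over $\overline{\mathbb F}$, each complex conjugation acts on $\mathrm{SL}_n$ by a conjugate of $g\mapsto{}^tg^{-1}$. In particular, it inverts a maximal torus.

Let $S$ be a finite set of places of $F^+$ containing those above $p\infty$ and those at which $\rho$ ramifies. A *Taylor–Wiles place* is a place $v\notin S$ which splits in $F(\zeta_p)$ and at which $\bar r(\operatorname{Frob}_v)$ has distinct eigenvalues. It has *level $N$* if $q_v\equiv1\bmod p^N$.

By a *lift* to a complete local $\mathcal O$-algebra $A$, we mean a continuous homomorphism $\rho'=a\rho$, where $a$ takes values in $\ker(\mathrm{SL}_n(A)\to\mathrm{SL}_n(A/\mathfrak m_A))$. For a finite set $Q$ of Taylor–Wiles places, let $R_Q$ be the universal deformation ring for lifts which are Fontaine–Laffaille above $p$ and minimally ramified at all other finite places outside $Q$. Write $\rho_Q$ for a universal lift.

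These local conditions are formally smooth, and the restriction to $I_v$ of a minimally ramified lift is conjugate to that of $\rho$ [CHT, §§2.4.1, 2.4.4]. At $v\in Q$, every lift is a sum of $n$ characters whose product is unramified. Their restrictions to inertia make $R_Q$ an algebra over $\mathcal O[\Delta_Q]$, where
$$\Delta_Q=\prod_{v\in Q}\ker\big(k(v)^\times(p)^n\xrightarrow{\ \text{product}\ }k(v)^\times(p)\big).$$
For $Q'\subset Q$, we have $R_Q\otimes_{\mathcal O[\Delta_Q]}\mathcal O[\Delta_{Q'}]=R_{Q'}$.

**3.4. Proposition.**

1. *The ring $R_Q$ is finite over $\mathcal O$, and each of its $\overline{\mathbb Q}_p$-points is automorphic. We identify $\mathcal A(Q)$ with the set of these points.*
2. *We have $|\mathcal A(Q)|\ge|\Delta_Q|$.*
3. *If $H^1(G_{F^+,S},\mathfrak g^*(1))\to\bigoplus_{v\in Q}H^1(F^+_v,\mathfrak g^*(1))$ is injective, then $R_Q/(\varpi)$ is a quotient of a power series ring over $\mathbb F$ in $(n-1)|Q|$ variables.*

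*Proof.* We use the following known results. Suppose that $p>2n+2$, that $\zeta_p\notin F$, that $\bar r|_{G_{F(\zeta_p)}}$ is absolutely irreducible, and that $\bar r$ has an automorphic, minimally ramified, Fontaine–Laffaille lift. Then the minimal deformation ring is finite over $\mathcal O$, and every finitely ramified Fontaine–Laffaille lift to $\overline{\mathbb Z}_p$ is automorphic. In case (U), these are [Th, Theorem 10.1] and [BLGGT, Theorem 4.2.1]. In case (M), see [DFG, §3]. Since $R_\emptyset$ is finite, so is $R_Q$, by Nakayama's lemma. This proves (1).

Consider the Greenberg–Wiles formula for the tangent space. The $p$-adic places contribute $[F^+:\mathbb Q]\,n(n-1)/2$, and by oddness the infinite places contribute the negative of this. A minimal condition contributes $0$. A place of $Q$ contributes $n-1$, or $0$ if the action of inertia is fixed. Under the hypothesis of (3), the dual Selmer group vanishes, so (3) follows.

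Now fix a character $\eta$ of $\Delta_Q$, with values in a finite extension $\mathcal O'$ of $\mathcal O$. The ring $R_Q\otimes_{\mathcal O[\Delta_Q],\eta}\mathcal O'$ represents a problem with formally smooth local conditions, whose Selmer and dual Selmer groups have the same dimension. By the usual presentation (as in [CHT, Corollary 2.2.12]), it is a quotient of a power series ring over $\mathcal O'$ with no more relations than variables. It is finite over $\mathcal O'$ and has dimension at least $1$, so it has a $\overline{\mathbb Q}_p$-point. This proves (2). ∎

**3.5.** We need a way to speak of one tensor construction applied to all lifts. A *template* is a finite free $\mathcal O$-module $W$ with an algebraic action of $\mathrm{SL}_n$ and a continuous action of $G_{F^+}$, which combine to an action of $\mathrm{SL}_n\rtimes G_{F^+}$. If $\rho'=a\rho$ is a lift to $A$, then $W(\rho')$ denotes $W\otimes_{\mathcal O}A$, with $g\in G_{F^+}$ acting as $a(g)g$.

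For example, let $\xi$ be an algebraic representation of $\mathrm{GL}_n$ over $\mathcal O$, and let $M$ be a representation of $G_F$. Then $W=\operatorname{Ind}_{G_F}^{G_{F^+}}(\xi(r)\otimes M)$ is a template, and $W(\rho')$ is obtained by replacing $r$ with the corresponding lift.

**3.6. Definition.** A template $W$ is *suitable* if, after enlarging $S$, the following hold.

1. $W$ is unramified outside $S$, and $H^1(I_v,W)$ is torsion-free for each finite $v\nmid p$.
2. For each $v\mid p$ and each local Fontaine–Laffaille lift $\rho'$ to $\mathcal O$, the representation $W(\rho')[1/p]$ is crystalline, with Hodge–Tate weights in $[-\frac{p-1}2,\frac{p-3}2]$.
3. We have $\overline W=\bigoplus_l\overline W_l$, where each $\overline W_l$ is stable under $\mathrm{SL}_n$ and $G_{F^+}$, is absolutely irreducible under $G_{F^+}$, and is a non-trivial $\mathfrak g$-module.
4. We have $p\ge2\operatorname{rank}W+2n^2+4$.

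**3.7.** Let $v\mid p$. Consider the finite $\mathcal O[G_{F^+_v}]$-modules $Z$ which are subquotients of lattices in crystalline representations with weights in the interval of (2). We recall the following facts from Fontaine–Laffaille theory [BK, Lemmas 4.4, 4.5 and Proposition 3.8].

There is an exact functor $Z\mapsto[\operatorname{Fil}^0D(Z)\to D(Z)]$ to two-term complexes. Its cohomology groups are $H^0(F_v^+,Z)$ and a subgroup $H^1_f(F_v^+,Z)\subset H^1(F_v^+,Z)$. These subgroups recover the Bloch–Kato condition in the limit. The subgroups attached to $\overline W$ and $\overline W^*(1)$ are exact annihilators.

For finite $v\nmid p$, let $H^1_f(F^+_v,Z)$ be the group of unramified classes. The same duality holds.

Now let $W$ be suitable, and let $M$ be an $R_Q$-module of finite length. At $v\mid p$, the module $W(\rho_Q)\otimes_{R_Q}M$ is of the kind just considered. Indeed, the local lifting ring is a power series ring over $\mathcal O$, so each of its open ideals contains a finite intersection of kernels of $\mathcal O$-points. We may therefore define
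$$\operatorname{Sel}(M)=\{y\in H^1(F^+,W(\rho_Q)\otimes_{R_Q}M): y_v\in H^1_f\text{ for all finite }v\}.$$
The group $\operatorname{Sel}(\mathbb F)=H^1_f(F^+,\overline W)$ is finite and does not depend on $Q$.

Suppose that $g\in G_{F(\zeta_p)}$ and that $\bar r(g)$ has distinct eigenvalues. Let $T\subset\mathrm{SL}_n$ be the maximal torus centralizing $\bar r(g)$. We call $g$ *admissible* if $\overline W^{\,g}\subset\overline W^{\,T}$. A Taylor–Wiles place is admissible if its Frobenius elements are.

**3.8. Proposition.** *Let $W$ be suitable, and let $Q$ consist of admissible places. There is a finite $R_Q$-module $\mathcal X_Q$ with $\operatorname{Sel}(M)=\operatorname{Hom}_{R_Q}(\mathcal X_Q,M)$, functorially in $M$. For each $x:R_Q\to\overline{\mathbb Q}_p$, with corresponding lift $\rho_x$, we have*
$$\dim H^1_f(F^+,W(\rho_x)[1/p])\le\dim \mathcal X_Q\otimes_{R_Q,x}\overline{\mathbb Q}_p .$$

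*Proof.* We show that $\operatorname{Sel}$ is left exact. Since $H^0(F^+,\overline W)=0$, the functor $M\mapsto H^1(F^+,W(\rho_Q)\otimes M)$ is left exact. It remains to check that, for $M'\subset M$, the local condition for $M'$ is the inverse image of that for $M$.

If $v\mid p$, this follows by comparing the long exact sequence of the complexes in 3.7 with that of Galois cohomology.

If $v\nmid p$ and $v\notin Q$, then $W(\rho_Q)\cong W\otimes_{\mathcal O}R_Q$ as an $I_v$-module. Hence
$$H^1(I_v,W(\rho_Q)\otimes M)=H^1(I_v,W)\otimes_{\mathcal O}M,$$
which is exact in $M$ by 3.6(1).

If $v\in Q$, the local representation centralizes a maximal torus $T$ of $\mathrm{SL}_n$ over $R_Q$, and inertia acts through $T$. Write $W(\rho_Q)=W^0\oplus W'$, where $W^0$ is the zero weight space. The summand $W'\otimes M$ has no local cohomology, because $v$ is admissible and $q_v\equiv1\bmod p$. The summand $W^0\otimes M$ is unramified, so $H^1(I_v,W^0\otimes M)$ is exact in $M$.

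Left exactness shows that $\operatorname{Sel}$ is represented by the Pontryagin dual $\mathcal X_Q$ of $\varinjlim_a\operatorname{Sel}((R_Q/\mathfrak m^a)^\vee)$. This module is finitely generated because $\operatorname{Sel}(\mathbb F)$ is finite.

Finally, suppose that $x$ has values in $\mathcal O'$. A lattice in $H^1_f(F^+,W(\rho_x)[1/p])$ then lies in $\varprojlim_a\operatorname{Sel}(\mathcal O'/p^a)=\operatorname{Hom}_{R_Q}(\mathcal X_Q,\mathcal O')$. This gives the inequality. ∎

## 4. Pairs of Taylor–Wiles places

In this section we prove our general result, leaving its specializations to §5.

**4.1.** Fix a suitable template $W$. Let $L_1/F(\zeta_p)$ be the extension cut out by $\bar r$ and $\overline W$, and put $L=L_1(\zeta_{p^\infty})$. Both are Galois over $F^+$.

Let $C\subset\operatorname{Gal}(L_1/F^+)$ be a union of conjugacy classes of admissible elements. We require $C$ to contain the image of some $g\in G_{F(\zeta_{p^\infty})}$. The set $\mathcal P$ of places outside $S$ with Frobenius in $C$ will be called an *admissible set*.

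For each summand $\overline W_l$, put
$$e_l=\sum_{v\mid p}\dim_{\mathbb F}D_v(\overline W_l)/\operatorname{Fil}^0-\sum_{v\mid\infty}\dim_{\mathbb F}H^0(F_v^+,\overline W_l).$$
By the Greenberg–Wiles formula,
$$e_l=\dim H^1_f(F^+,\overline W_l)-\dim H^1_f(F^+,\overline W_l^*(1)).$$
Define an integer $b_l$ as follows.

- If $\overline W_l\not\cong\overline W_l^*(1)$, then $b_l=\max(e_l,0)$.
- If there is a perfect symmetric pairing $\overline W_l\times\overline W_l\to\mathbb F(1)$ which is invariant under $G_{F^+}$ and $\mathfrak g$, then $b_l=0$.
- Otherwise, $b_l=1$.

Put $b=\sum_lb_l$.

**4.2. Theorem.** *Let $W$ be a suitable template, and let $\mathcal P$ be an admissible set. Then*
$$\dim H^1_f(F^+,W(\rho_{\pi'})[1/p])\le b$$
*for almost all $\pi'$ with level in $\mathcal P$.*

**4.3.** Conditions (1) and (2) of Definition 3.6 were used to construct $\mathcal X_Q$. Conditions (3) and (4) will make the Selmer classes independent. Admissibility prevents the residual Selmer group from growing with the level.

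Fix $g$ as in 4.1. Let $T$ be the corresponding torus, with Lie algebra $\mathfrak t$, and fix a non-zero element $X\in\mathfrak t$. As $\mathfrak g$ is simple, $X$ acts non-trivially on every $\overline W_l$. Put $s=\dim H^1_f(F^+,\overline W)$, and enlarge $E$ so that $|\mathbb F|>s$. We use a fixed primitive $p$th root of unity to identify $\mathbb F(1)$ with $\mathbb F$ as a vector space.

**4.4. Lemma.** *We have $H^1(L/F^+,Z)=0$ for $Z=\overline W$, $\overline W^*(1)$, $\mathfrak g$ and $\mathfrak g^*(1)$.*

*Proof.* The group $\Gamma=\operatorname{Gal}(L_1/F^+)$ acts faithfully and semisimply on
$$U=\operatorname{Ind}_{G_F}^{G_{F^+}}\bar r\oplus\overline W\oplus\mathbb F(1),$$
so it has no non-trivial normal $p$-subgroup. By [Gu, Theorem A], a faithful representation of such a group in characteristic $p$ is semisimple if its dimension is at most $p-2$. Apply this to the sum of $U$ and an extension of $\mathbb F$ by $Z$, as 3.6(4) permits. We obtain $H^1(\Gamma,Z)=0$.

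The subgroup $\operatorname{Gal}(L/L_1)$ is central, and $Z^{G_{F^+}}=0$. Inflation–restriction finishes the proof. ∎

**4.5.** Choose cocycles $y_1,\dots,y_s$ and $z_1,\dots,z_t$ representing bases of $H^1_f(F^+,\overline W)$ and $H^1_f(F^+,\overline W^*(1))$. We take each of them to have values in a single summand. On a summand with $\overline W_l\cong\overline W_l^*(1)$, we use the same cocycles for both bases.

Define a Galois equivariant pairing
$$\mu:\overline W\times\overline W^*(1)\to\mathfrak g^*(1),\qquad \mu(w,w')(Y)=\langle Yw,w'\rangle .$$

**4.6. Lemma.** *There are continuous $1$-cochains $\kappa_{ij}:G_{F^+}\to\mathfrak g^*(1)$ with $d\kappa_{ij}=y_i\cup_\mu z_j$.*

*Proof.* Let $v$ be a finite place, and let $Y\in H^0(F_v^+,\mathfrak g)$. Then $Y$ is an endomorphism of the local Galois module $\overline W$, so it preserves $H^1_f$. Hence $Yy_i\cup z_j$ has local invariant zero. By local duality, $y_i\cup_\mu z_j$ is trivial at $v$. It is trivial at infinity because $p$ is odd.

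By Poitou–Tate duality, the group of everywhere locally trivial classes in $H^2(F^+,\mathfrak g^*(1))$ is dual to the corresponding subgroup of $H^1(F^+,\mathfrak g)$. By the Chebotarev density theorem, the latter lies in $H^1(L_1/F^+,\mathfrak g)$, which is zero. ∎

We take $\kappa_{ij}=0$ when $y_i$ and $z_j$ belong to different summands.

Let $\gamma=\sigma\tau\sigma^{-1}\tau^{-1}$, where $\sigma,\tau\in G_L$. Every $1$-cocycle with values in $\overline W$, $\overline W^*(1)$ or $\mathfrak g^*(1)$ restricts to a homomorphism on $G_L$, so it vanishes on $\gamma$. The equation defining $\kappa_{ij}$ therefore gives
$$\kappa_{ij}(\gamma g')=\kappa_{ij}(\gamma)+\kappa_{ij}(g')\qquad(g'\in G_{F^+}).\tag{4.1}$$
Taking $g'=\tau\sigma$, and using that equation twice more, we find
$$B(\gamma)_{ij}:=\kappa_{ij}(\gamma)(X)=\langle Xy_i(\tau),z_j(\sigma)\rangle-\langle Xy_i(\sigma),z_j(\tau)\rangle.\tag{4.2}$$

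**4.7. Lemma.** *There are commutators $\gamma_1,\dots,\gamma_d$ of elements of $G_L$, and scalars $c_1,\dots,c_d\in\mathbb F$, such that $B=\sum_kc_kB(\gamma_k)$ has rank at least $s-b$.*

*Proof.* Let $\mathcal B$ be the $\mathbb F$-span of the matrices $B(\gamma)$. These matrices are block diagonal. Consider the block belonging to $\overline W_l$, of size $s_l\times t_l$.

Suppose first that $\overline W_l\not\cong\overline W_l^*(1)$. The values of the $y_i$ and $z_j$ on $G_L$ span a Galois submodule of $\overline W_l^{s_l}\oplus\overline W_l^*(1)^{t_l}$. If it were proper, Schur's lemma would give a non-trivial linear combination of the $y_i$, or of the $z_j$, vanishing on $G_L$. This contradicts Lemma 4.4, so the values span the whole space.

The right side of (4.2) is bilinear in the values at $\sigma$ and at $\tau$. Since $X$ acts non-trivially, the projection of $\mathcal B$ to this block contains every elementary matrix $E_{ij}$. It thus contains a matrix of rank $\min(s_l,t_l)=s_l-b_l$.

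Suppose next that $\overline W_l\cong\overline W_l^*(1)$. The values of the $y_i$ span $\overline W_l^{s_l}$, for the same reason. Put $\beta(w,w')=\langle Xw,w'\rangle$, which is a non-zero bilinear form. By (4.2), the projection of $\mathcal B$ contains all the matrices
$$\beta(w,w')E_{ij}-\beta(w',w)E_{ji}.$$
If $\beta$ is symmetric, these span the alternating matrices, and we obtain rank at least $s_l-1$. If $\beta$ is not symmetric, exchange $w$ and $w'$ and subtract. The span then contains all symmetric matrices, and we obtain rank $s_l$. When the pairing on $\overline W_l$ is symmetric and $\mathfrak g$-invariant, $\beta$ is alternating, so we are in this second case.

Each block with $s_l>b_l$ therefore has a minor of size $s_l-b_l$ which is a non-zero polynomial on $\mathcal B$. The product of these minors has degree at most $s<|\mathbb F|$, so it is non-zero at some point of $\mathcal B$. ∎

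**4.8.** Choose a finite set $S'\supset S$ such that all the $\kappa_{ij}$ are inflated from $G_{F^+,S'}$.

We make a finite, non-empty list of elements of the coset $G_Lg$. It begins with the pairs
$$\gamma_1g,\ g,\quad\gamma_2g,\ g,\quad\dots,\quad\gamma_dg,\ g .$$
We then append elements $g'$ such that the maps $u\mapsto u(g')|_{\mathfrak t}$ are jointly injective on $H^1(G_{F^+,S},\mathfrak g^*(1))$. This is possible. For a non-zero class $u$, the set $u(G_L)$ spans $\mathfrak g^*(1)$ by Lemma 4.4, and $u(\sigma g)=u(\sigma)+u(g)$ for $\sigma\in G_L$.

Let $L'/F^+$ be a finite Galois extension containing $L_1$. We take it so large that the $y_i$, $z_j$, $\kappa_{ij}$, and all $1$-cocycles $G_{F^+,S'}\to\mathfrak g^*(1)$, factor through its Galois group.

A *test set of level $N$* is a set of distinct places outside $S'$, one for each entry of the list, whose Frobenius classes in $\operatorname{Gal}(L'(\zeta_{p^N})/F^+)$ are those of the entries. Its members belong to $\mathcal P$ and have level $N$. Its cardinality does not depend on $N$, and it satisfies the hypothesis of Proposition 3.4(3).

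**4.9. Proposition.** *Let $Q$ be a test set. There is a homomorphism $R_Q\to\mathbb F[\varepsilon]$ for which the image of $\operatorname{Sel}(\mathbb F[\varepsilon])\to\operatorname{Sel}(\mathbb F)$ has dimension at most $b$.*

*Proof.* Let $v_k,v'_k$ be the places corresponding to the pair $\gamma_kg,g$. Choose their decomposition groups so that the Frobenius elements in $\operatorname{Gal}(L'/F^+)$ are exactly these elements.

At each of these places, $H^1(F_v^+,\mathfrak g)/H^1_{\rm ur}\cong\mathfrak t$. We call the image of a class its *residue*. With a suitable universal sign, the local pairing of a class of residue $Y$ with an unramified cocycle $u$ valued in $\mathfrak g^*(1)$ is $u(\operatorname{Frob}_v)(Y)$.

*The tangent vector.* Every cocycle $u:G_{F^+,S'}\to\mathfrak g^*(1)$ satisfies $u(\gamma_kg)=u(g)$. The Poitou–Tate sequence therefore provides a cocycle $h:G_{F^+}\to\mathfrak g$ whose class

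- is locally trivial on $S'$;
- has residue $c_kX$ at $v_k$, and $-c_kX$ at $v'_k$;
- is unramified at all other places.

The lift $(1+\varepsilon h)\bar\rho$ defines the required homomorphism $R_Q\to\mathbb F[\varepsilon]$.

*A global $2$-cocycle.* Take a class in $\operatorname{Sel}(\mathbb F[\varepsilon])$, and represent it by $y+\varepsilon y'$, where $y=\sum_ia_iy_i$. The cocycle relation reads $dy'=-h\cup y$. Fix $j$, and write $z=z_j$ and $\kappa=\sum_ia_i\kappa_{ij}$. Then
$$\Omega=y'\cup z-h\cup\kappa$$
is a $2$-cocycle with values in $\mathbb F(1)$, since
$$d\Omega=-(h\cup y)\cup z+h\cup(y\cup_\mu z)=0 .$$

We compute its local invariants. Locally, we may conjugate by $1+\varepsilon Y$ for any $Y\in\mathfrak g$. This replaces $h$ by $h-dY$ and $y'$ by $y'+Yy$, and changes $\Omega$ by the coboundary $d(Y\cup\kappa)$.

At $v\in S'$, we may thus assume that $h=0$. Then $y'$ is a cocycle in $H^1_f(F_v^+,\overline W)$, so $\Omega=y'\cup z$ has invariant zero. At a place outside $S'$ other than the $v_k$ and $v'_k$, all the cochains are unramified, and the invariant is again zero.

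*The invariant at $v=v_k$ or $v_k'$.* Let $\phi$ be the chosen Frobenius element. Since $H^1(F_v^+,\mathfrak g)=H^1(F_v^+,\mathfrak t)$, we may assume that $h$ has values in $\mathfrak t$.

Write $z=z^0+z^1$, where $z^0$ has values in the zero weight space of $T$, and $z^1$ in the sum of the other weight spaces. By admissibility, $z^1=dw$, where $w=(g-1)^{-1}z^1(\phi)$. The zero weight component of $y'$ is an unramified cocycle, so $y'\cup z^0$ has invariant zero. Moreover, $y'\cup dw$ differs from $dy'\cup w=-h\cup y\cup w$ by a coboundary. Thus $\Omega$ is cohomologous to $-h\cup u$, where
$$u=(\kappa+y\cup_\mu w)|_{\mathfrak t}.$$

The cochain $u$ is unramified. It is a cocycle, because $du=(y\cup_\mu z^0)|_{\mathfrak t}=0$. Its value on Frobenius is
$$u(\phi)=\big(\kappa(\phi)+\mu(y(\phi),gw)\big)|_{\mathfrak t}.$$

*Cancellation.* The values $y(\phi)$ and $z(\phi)$, and hence $w$, are the same at $v_k$ and at $v'_k$. By (4.1), the sum of the invariants at these two places is $-c_k\kappa(\gamma_k)(X)$. Global reciprocity now gives
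$$\sum_ia_iB_{ij}=0\qquad\text{for every }j .$$
By Lemma 4.7, the solutions $(a_i)$ form a space of dimension at most $b$. ∎

**4.10. Corollary.** *There is a constant $c$, independent of $N$ and $Q$, with the following property. If $Q\subset\mathcal P$ contains a test set of level $N$, then the proportion of $\pi'\in\mathcal A(Q)$ with $\dim H^1_f(F^+,W(\rho_{\pi'})[1/p])>b$ is at most $cp^{-N}$.*

*Proof.* Let $Q_1\subset Q$ be the test set, and put $m=(n-1)|Q_1|$. Define
$$\Delta=\Delta_{Q_1}/p^N\cong(\mathbb Z/p^N)^m,\qquad A=R_Q\otimes_{\mathcal O[\Delta_Q]}\mathbb F[\Delta].$$
The ring $A$ is a quotient of $R_{Q_1}/(\varpi)$, and hence of $\mathbb F[[x_1,\dots,x_m]]$, by Proposition 3.4(3).

Put $c_0=\dim R_\emptyset/(\varpi)$, and let $\mathfrak a$ be the augmentation ideal of $\mathbb F[\Delta]$. Then $\mathfrak m_A^{c_0}\subset\mathfrak aA$ and $\mathfrak a^{mp^N}=0$. Thus $\mathfrak m_A^D=0$ for $D=c_0mp^N$.

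The homomorphism $R_{Q_1}\to\mathbb F[\varepsilon]$ of Proposition 4.9 factors through $A$, since $1+\varepsilon\mathbb F$ has exponent $p$. Put $J=\operatorname{Fitt}_b\mathcal X_Q$. Fitting ideals commute with base change, so Proposition 3.8 and Lemma 2.3 give
$$\dim A/JA\le s(c_0m)^{m-1}p^{N(m-1)}.$$
Applying Lemma 2.2 to the kernel of $\Delta_Q\to\Delta$, we obtain
$$\dim R_Q/(\varpi,J)\le s(c_0m)^{m-1}p^{-N}|\Delta_Q| .$$
By Lemma 2.1 and Proposition 3.8, this bounds the number of exceptional $\pi'$. Finally, $|\mathcal A(Q)|\ge|\Delta_Q|$ by Proposition 3.4(2). ∎

*Proof of Theorem 4.2.* By Corollary 4.10, it suffices to show that, for each fixed $N$, the sets $Q\subset\mathcal P$ containing a test set of level $N$ have density one.

Let $\delta>0$ be the density of $\mathcal P$. By Wirsing's theorem [Wi], the number of $Q$ with $\prod_{v\in Q}q_v\le x$ is asymptotic to $c_{\mathcal P}\,x(\log x)^{\delta-1}$, where $c_{\mathcal P}>0$. Removing a place $v$ from $\mathcal P$ divides the constant by $1+q_v^{-1}$. Hence any finitely many of the events $v\in Q$ are asymptotically independent, with probabilities $1/(q_v+1)$.

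For each entry of the list in 4.8, the places with the required Frobenius class have positive density, so the sum of these probabilities over them diverges. Almost every $Q$ therefore contains any prescribed number of such places. Since the list is finite, almost every $Q$ contains a test set. ∎

## 5. Deduction of main theorems

Let $\xi$ be an irreducible algebraic representation of $\mathrm{GL}_n$ of dimension greater than $1$, with a fixed model over $\mathbb Z$. Let $M$ be a continuous representation of $G_F$ on a finite free $\mathcal O$-module. We say that $\overline M$ is *independent of $\bar r$* if the image under $\bar r$ of the kernel of $\operatorname{Ind}_{G_F}^{G_{F^+}}\overline M$ contains $\mathrm{SL}_n(\mathbb F_p)$.

**5.1. Theorem.** *Put $V=\xi(r)\otimes M$, and assume the following.*

1. *$\overline M$ is absolutely irreducible and independent of $\bar r$.*
2. *$M$ is finitely ramified and crystalline above $p$, and $H^1(I_v,V)$ is torsion-free for each finite $v\nmid p$.*
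3. *There is an integer $w\ge0$ such that $\mathrm{HT}_{\tau c}(V)=w-\mathrm{HT}_\tau(V)$ for all embeddings $\tau:F\to\overline{\mathbb Q}_p$, where $c$ is complex conjugation.*
4. *Either $M$ is a Tate twist of a representation with finite image, or $\xi|_{\mathrm{SL}_n}$ is not self-dual.*
5. *$p$ is sufficiently large in terms of $\xi$, the rank of $M$, and the Hodge–Tate weights of $V$.*

*Then $W=\operatorname{Ind}_{G_F}^{G_{F^+}}V$ is suitable, and it has admissible sets. For any admissible set $\mathcal P$, we have $H^1_f(F,\xi(r_{\pi',\iota})\otimes M)=0$ for almost all $\pi'$ with level in $\mathcal P$.*

*Proof.* Conditions (1), (2) and (4) of Definition 3.6 follow at once from the hypotheses and Shapiro's lemma.

The group $\mathrm{SL}_n(\mathbb F_p)$ is perfect. By independence, each of its elements is therefore $\bar r(g)$ for some $g\in G_{F(\zeta_{p^\infty})}$ acting trivially on $\operatorname{Ind}\overline M$. Such a $g$ acts on $\overline W$ through the algebraic action of $\bar r(g)$. For large $p$, there is a regular diagonal element of $\mathrm{SL}_n(\mathbb F_p)$ on which no non-zero weight of $\overline W$ is trivial. This gives an admissible element, and hence an admissible set.

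For large $p$, the representation $\bar\xi$ is absolutely irreducible under $\mathrm{SL}_n(\mathbb F_p)$ and non-trivial under $\mathfrak g$. It follows that $\overline V$ is absolutely irreducible. Also, root subgroups act on $\overline W$ by polynomials of degree less than $p$. A Galois stable subspace of $\overline W$ is stable under $\mathrm{SL}_n(\mathbb F_p)$, and therefore under $\mathrm{SL}_n$.

There are now two cases. In each, $\overline W$ satisfies 3.6(3), and we show that $e_l\le0$. The dimension of $D/\operatorname{Fil}^0$ counts the negative Hodge–Tate weights.

*First case: we are in case (U), and $\overline V\not\cong\overline V^c$.* Then $\overline W$ is absolutely irreducible. Each infinite place contributes $-\dim V$ to its Euler characteristic. Each pair $\{\tau,\tau c\}$ contributes
$$\#\{h\in\mathrm{HT}_\tau(V):h<0\}+\#\{h\in\mathrm{HT}_\tau(V):h>w\}\le\dim V .$$
So $e_l\le0$.

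*Second case: we are in case (M), or $\overline V\cong\overline V^c$.* Then each $\overline W_l$ is an extension of $\overline V$ to $G_{F^+}$. Restricting to $\mathrm{SL}_n(\mathbb F_p)$ shows that $\xi|_{\mathrm{SL}_n}$ is self-dual. Thus $M$ is a Tate twist of a representation with finite image.

By Fontaine–Laffaille theory, $\mathrm{HT}_\tau(V)=\mathrm{HT}_{\tau c}(V)$, so this multiset is symmetric about $w/2$. Let $d_0$ be the dimension of the zero weight space of $\mathrm{SL}_n$ in $V$. Each zero weight contributes a Hodge–Tate weight equal to the mean, which is $w/2\ge0$. There are therefore at most $(\dim V-d_0)/2$ negative weights at each embedding.

On the other hand, a complex conjugation inverts a maximal torus, so it exchanges the non-zero weight spaces of $\overline W_l$ in pairs. Its fixed space has dimension at least $(\dim V-d_0)/2$. So $e_l\le0$ here too.

In both cases, the mean of the Fontaine–Laffaille weights of $\overline W_l$ is $w/2$, while that of $\overline W_l^*(1)$ is $-1-w/2$. These two modules are therefore not isomorphic, and $b=0$. The result follows from Theorem 4.2 and Shapiro's lemma. ∎

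**5.2.** Let $K/F$ be a finite extension, and let $\widetilde K$ be its Galois closure over $F^+$. Enlarge $S$ to contain the places ramified in $\widetilde K$. We define $\mathcal P(\xi,K)$ to be the set of Taylor–Wiles places $v$ such that
$$\lambda(\bar r(\operatorname{Frob}_v))^{[\widetilde K:F^+]}\ne1$$
for every weight $\lambda$ of $\xi$ which is not a power of the determinant. Here $\bar r(\operatorname{Frob}_v)$ is taken in diagonal form.

**5.3. Corollary.** *In either case (U) or (M), suppose that $\xi(r)(j)$ has non-negative weight, and that $p$ is sufficiently large in terms of $\pi,K,\xi,j$. Then $H^1_f(K,\xi(r_{\pi',\iota})(j))=0$ for almost all $\pi'$ with level in $\mathcal P(\xi,K)$.*

*Proof.* Restriction to $\widetilde K$ is injective, so we may assume that $K=\widetilde K$. By Shapiro's lemma, it is enough to apply Theorem 5.1 with $M=\sigma(j)$, for each irreducible representation $\sigma$ of $\operatorname{Gal}(K/F)$.

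Take $p$ unramified in $K$ and prime to $[K:F^+]$. Then $\overline M$ is absolutely irreducible. It is independent of $\bar r$, because $\mathrm{SL}_n(\mathbb F_p)$ is generated by elements of order $p$. Hypothesis (3) follows from the self-duality properties of $r$.

It remains to check the condition on inertia. For large $p$, there is a subgroup of $I_v$, of index prime to $p$, which acts trivially on $M$ and unipotently on $r$. By minimality, a generator of its image is conjugate over $\mathcal O$ to a unipotent Jordan matrix $u$. Thus $H^1(I_v,V)$ is a direct summand of a sum of copies of $\mathcal O\otimes\xi_{\mathbb Z}/(u-1)\xi_{\mathbb Z}$. There are only finitely many possible $u$, so this is torsion-free for large $p$.

Finally, the eigenvalues of $\sigma$ have order dividing $[K:F^+]$, so the places of $\mathcal P(\xi,K)$ are admissible. For large $p$, the diagonal element chosen in the proof of Theorem 5.1 can be taken to satisfy the inequalities of 5.2. Hence $\mathcal P(\xi,K)$ is an admissible set. ∎

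**5.4. Corollary.** *In case (U), suppose that $n\ge3$. Let $\pi_0$ be an everywhere unramified, cuspidal, regular algebraic representation of $\mathrm{GL}_n(\mathbb A_F)$ of the same weight as $\pi$. Suppose that $\bar r_{\pi_0,\iota}$ is irreducible and independent of $\bar r$, and that $p$ is sufficiently large in terms of $\pi$. Then*
$$H^1_f(F,\operatorname{Hom}(r_{\pi_0,\iota},r_{\pi',\iota}))=0$$
*for almost all $\pi'$ with level in any admissible set.*

*Proof.* By the main theorem of [AHTW2] and its corollary on monodromy, $r_{\pi_0,\iota}$ is crystalline above $p$, with the same Hodge–Tate weights as $r$. By [Va], it is unramified at the other finite places. Apply Theorem 5.1 with $\xi$ the standard representation, $M$ a lattice in $r_{\pi_0,\iota}^\vee$, and $w=0$. The condition on inertia is checked as in Corollary 5.3. ∎

**5.5. Corollary.** *In case (M), suppose that $\pi$ is attached to an elliptic curve without complex multiplication. Let $K/\mathbb Q$ be a finite Galois extension, and let $p$ be sufficiently large. Then $(p,\iota)$ is good. For almost all $\pi'$ with level in $\mathcal P(\mathrm{std},K)$, and for every irreducible representation $\sigma$ of $\operatorname{Gal}(K/\mathbb Q)$, we have*
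$$\dim H^1_f(\mathbb Q,r_{\pi',\iota}(1)\otimes\sigma^\vee)\le\begin{cases}1&\text{if $\sigma$ is orthogonal,}\\0&\text{otherwise.}\end{cases}$$
*The same bounds hold for the multiplicity of $\sigma$ in $A_{\pi'}(K)\otimes_{\operatorname{End}A_{\pi'}}\overline{\mathbb Q}_p$, where $A_{\pi'}$ is the abelian variety attached to $\pi'$.*

*Proof.* By Serre's open image theorem, $\bar r$ is surjective for large $p$. The lift $r$ is minimally ramified if $p\ge5$ and $p$ divides no negative valuation of the $j$-invariant. So $(p,\iota)$ is good.

The arguments above show that $W=r(1)\otimes\sigma^\vee$ is suitable, that $\overline W$ is absolutely irreducible, and that $\mathcal P(\mathrm{std},K)$ is admissible. The Euler characteristic of $\overline W$ is $\dim\sigma-\dim\sigma=0$.

We have $\overline W\cong\overline W^*(1)$ exactly when $\sigma$ is self-dual. If $\sigma$ is symplectic, the product of its pairing with the Weil pairing is symmetric and $\mathfrak g$-invariant. Thus $b=1$ if $\sigma$ is orthogonal, and $b=0$ otherwise. Theorem 4.2 gives the first assertion, and the injectivity of the Kummer map gives the second. ∎
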